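\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[textwidth=14.5cm,textheight=22cm,centering]{geometry}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{prob}[thm]{Problem}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{subsection}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\mathrm e}
\newcommand{\diff}{\mathrm d}
\newcommand{\imag}{\mathrm i}
\newcommand{\kk}{\mathrm k}
\newcommand{\Ordo}{\mathrm O}
\newcommand{\ordo}{\mathrm o}
\newcommand{\dbar}{\bar\partial}
\newcommand{\hphi}{\hat\varphi}
\newcommand{\ve}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Boundary universality in several variables]
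{Polynomial kernels on strictly pseudoconvex domains and boundary
universality in several complex variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K_n$ be the reproducing kernel of the polynomials of degree at most $n$ on
a bounded domain $\Omega\subset\C^d$, for surface measure ($\gamma=d$) or volume
($\gamma=d+1$) with a continuous positive density. We show that if $\Omega$ is
strictly pseudoconvex, with $C^2$ boundary and polynomially convex closure, then
in suitable coordinates about any boundary point
\[
\frac{K_n\big((\frac{\xi_1}{n},\frac{\xi'}{\sqrt n}),
(\frac{\eta_1}{n},\frac{\eta'}{\sqrt n})\big)}{K_n(0,0)}
\longrightarrow
\gamma\int_0^1t^{\gamma-1}\e^{t(\xi_1+\bar\eta_1+\langle\xi',\eta'\rangle)}\diff t .
\]
This answers a question of Bloom and Shiffman. We also obtain the boundary
asymptotics of the Christoffel function and the local density of zeros of random
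polynomials. These results follow from a hard edge universality theorem for the
weighted kernels of an ample line bundle along a $C^2$ hypersurface. The proof
uses a foliation by lines that resembles the \emph{orthogonal foliation} of
Hedenmalm and Wennman. We show that
such a foliation exists locally and to leading order, and we use it to build
quasipolynomials, which are then corrected by $\dbar$-methods.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Orthogonal polynomials in several variables}
Let $\Omega\subset\C^d$ be a bounded open set with $C^2$ boundary, and let $w$
be a positive continuous function on $\overline\Omega$. We consider two
measures, distinguished by an index $\iota$:
\[
\diff\mu=w\,\diff S\ \text{ on }\partial\Omega\quad(\iota=0),\qquad
\diff\mu=w\,\diff\lambda\ \text{ on }\Omega\quad(\iota=1).
\]
Here $\diff S$ is surface measure and $\diff\lambda$ is Lebesgue measure. We put
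$\gamma=d+\iota$. Orthonormalizing the monomials in $L^2(\mu)$, in order of
increasing total degree, gives polynomials $p_\alpha$. The kernel
\[
K_n(z,\zeta)=\sum_{|\alpha|\le n}p_\alpha(z)\overline{p_\alpha(\zeta)}
\]
does not depend on how monomials of equal degree are ordered. It has the
extremal property
\begin{equation}\label{eq:extremal}
K_n(z,z)=\max\big\{|p(z)|^2:\ \deg p\le n,\ \|p\|_{L^2(\mu)}=1\big\},
\end{equation}
and $1/K_n(z,z)$ is called the \emph{Christoffel function}.

\subsection{Boundary asymptotics in one variable}
For $d=1$ and an analytic boundary curve, Szeg\H{o} ($\iota=0$) and Carleman
($\iota=1$) expressed the orthogonal polynomials in terms of the exterior
conformal mapping. Shiffman and Zelditch \cite{SZ} deduced that $K_n$ has a
universal limit at the scale $1/n$ about a boundary point, and hence that the
zeros of Gaussian random polynomials have universal local statistics there.
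Totik \cite{Totik} found the asymptotics of the Christoffel function for systems
of $C^2$ curves and domains. Lubinsky \cite{Lub} obtained the scaling limit for
a wide class of area measures.

With varying weights, the same kernels describe the eigenvalues of random normal
matrices. Hedenmalm and Wennman \cite{HW} proved universality at the free
boundary of the droplet, using a flow of loops along which the planar
orthogonality relations decouple. Cronvall and Wennman \cite{CW} later treated
hard edges in the plane.

\subsection{The boundary scaling problem}
In $\C^d$, the Green function is replaced by the extremal function
\[
V=\sup\big\{v:\ v\text{ plurisubharmonic},\ v\le\log^+|z|+\Ordo(1),\
v\le0\text{ on }\overline\Omega\big\}.
\]
It vanishes exactly on the polynomial hull of $\overline\Omega$. Its normalized
Monge--Amp\`ere measure is the equilibrium measure $\mu_{\rm eq}$. The
macroscopic picture is known: $(2n)^{-1}\log K_n(z,z)\to V(z)$ by \cite{BS}, and
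a theorem of Berman, Boucksom and Witt Nystr\"om \cite[Theorem~B]{BBW} gives
\begin{equation}\label{eq:BBW}
\tbinom{n+d}{d}^{-1}K_n(z,z)\,\diff\mu(z)\to\diff\mu_{\rm eq}
\quad\text{weakly}.
\end{equation}
The microscopic question was raised in \cite{SZ}. Bloom and Shiffman \cite{BS}
computed the limiting density of zeros for the sphere and left the general case
open (see also the introduction of \cite{Berman}).

\begin{prob}\label{prob}
For $d\ge2$, find the scaling limit of $K_n$, and of the zeros of the associated
random polynomials, at the boundary of a strictly pseudoconvex domain.
\end{prob}

Karami \cite{Karami} solved this for complete Reinhardt domains, where a torus
symmetry is available. Berman \cite{Berman} studied the weighted problem on
pseudoconcave domains. He obtained a scaling limit along subsequences, at almost
every boundary point, provided that the curvatures of the boundary and of the
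weight satisfy a compatibility condition. The free boundary problem in $\C^d$,
considered by Molag \cite{Molag}, belongs to a different scaling regime.

The difficulty is the lack of a conformal mapping. For smooth strictly lineally
convex domains, Lempert's theory provides a foliation of the exterior by discs
on which $V$ is harmonic \cite{Lempert,BLM}. No such description is available
for a general strictly pseudoconvex domain.

\subsection{Summary of results}
Let $\mathcal L(z_0)$ be the determinant of the Levi form at
$z_0\in\partial\Omega$, computed from a defining function whose gradient has
length $2$. Thus $\mathcal L=1$ on the unit sphere. We write
$z=(z_1,z')\in\C\times\C^{d-1}$ and
\[
\delta_r\xi=(r^2\xi_1,r\xi').
\]

\begin{thm}\label{thm:poly}
Let $z_0\in\partial\Omega$ be a strictly pseudoconvex point, near which
$\overline\Omega$ coincides with its polynomial hull. Then $V$ has a positive
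outer normal derivative $\tau(z_0)$, and
\begin{equation}\label{eq:chr}
\lim_{n\to\infty}n^{-\gamma}K_n(z_0,z_0)
=\frac{2^{\iota}\,\tau(z_0)^\gamma\mathcal L(z_0)}{2\pi^d\,\gamma\,w(z_0)} .
\end{equation}
Moreover, there are holomorphic coordinates centered at $z_0$, independent of
$\mu$, in which, with $r=n^{-1/2}$,
\begin{equation}\label{eq:univ}
\lim_{n\to\infty}\frac{K_n(\delta_r\xi,\delta_r\eta)}{K_n(0,0)}
=\gamma\int_0^1t^{\gamma-1}
\e^{t(\xi_1+\bar\eta_1+\langle\xi',\eta'\rangle)}\diff t
\end{equation}
locally uniformly on $\C^d\times\C^d$.
\end{thm}

\begin{cor}\label{cor:chr}
Suppose that $\Omega$ is strictly pseudoconvex and $\overline\Omega$ is
polynomially convex. Then $\tau$ is continuous, \eqref{eq:chr} holds uniformly
on $\partial\Omega$, and
$\diff\mu_{\rm eq}=\frac{(d-1)!}{2\pi^d}\tau^d\mathcal L\,\diff S$.
In particular, for $\iota=0$,
\[
\tbinom{n+d}{d}^{-1}K_n(z,z)\to\frac{\diff\mu_{\rm eq}}{\diff\mu}(z)
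\quad\text{uniformly on }\partial\Omega .
\]
\end{cor}

\begin{cor}\label{cor:zeros}
In the setting of Theorem~\ref{thm:poly}, let
$p=\sum_{|\alpha|\le n}c_\alpha p_\alpha$, with independent standard complex
Gaussian coefficients. Then $K_n(0,0)^{-1/2}p\circ\delta_r$ converges in law to
the Gaussian entire function with covariance \eqref{eq:univ}. In the variable
$\xi$, the expected density of common zeros of $d$ independent copies of $p$
converges locally uniformly to
\[
\frac{d!}{\pi^d}\,G''(h)\,G'(h)^{d-1},\qquad h=2\Re\xi_1+|\xi'|^2,\quad
G(h)=\log\int_0^1t^{\gamma-1}\e^{th}\diff t .
\]
\end{cor}

These statements are special cases of a weighted theorem. Let $L$ be an ample
line bundle on a compact connected complex manifold $X$ of dimension $d$. Let
$\varphi$ be a continuous metric on $L$, written additively, and let $\mu$ be a
finite positive measure on a compact set $E\subset X$. From now on, $K_n$ is the
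reproducing kernel of $H^0(X,L^n)$ with the norm
$\|s\|^2=\int|s|^2\e^{-n\varphi}\diff\mu$. A \emph{competitor} is a
plurisubharmonic (psh) metric on $L$ which is at most $\varphi$ on $E$. The
supremum of all competitors is denoted by $\hphi$.

\begin{defn}\label{def:adm}
The data are \emph{admissible} at $z_0\in E$ if the following hold.
\begin{enumerate}[(i)]
\item The metric $\hphi$ is continuous, and $\mu$ has the Bernstein--Markov
property: $\sup_E|s|^2\e^{-n\varphi}\le\e^{\ordo(n)}\|s\|^2$, uniformly for
$s\in H^0(X,L^n)$.
\item Near $z_0$, the metric $\varphi$ is $C^2$, and there is a real $C^2$
function $\rho$ with $\rho(z_0)=0$ and $\diff\rho(z_0)\ne0$ such that either
$E=\{\rho=0\}$ and $\diff\mu=w\,\diff S$ ($\iota=0$), or $E=\{\rho\le0\}$ and
$\diff\mu=w\,\diff\lambda$ ($\iota=1$). Here $w$ is continuous and positive.
\item There is a strictly psh $C^2$ function $\psi$ near $z_0$ with
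$\psi\le\hphi$ and $\psi(z_0)=\varphi(z_0)$.
\end{enumerate}
\end{defn}

Put $\Sigma=\{\rho=0\}$. We choose coordinates centered at $z_0$, and a frame of
$L$, so that the second order Taylor polynomials of $\rho-2\Re z_1$ and of
$\varphi$ are Hermitian forms. This is done by absorbing the pluriharmonic terms
into $z_1$ and into the frame. Let $B$ and $A$ be the respective restrictions of
these forms to $\{z_1=0\}$, and put
\[
A_t=A+tB,\qquad \rho_0(\xi)=2\Re\xi_1+B(\xi').
\]
The density $w$ and the kernel $K_n$ are expressed in these coordinates and this
frame.

\begin{thm}\label{thm:main}
Assume that the data are admissible at $z_0$. Then the one-sided limits
\[
\tau_\pm=\lim_{x\to0^\pm}\frac{(\hphi-\varphi)(x,0)}{\rho(x,0)}
\qquad(x\in\R)
\]
exist, $\tau_-\le\tau_+$, and $A_t$ is positive definite for $\tau_-<t<\tau_+$.
With $r=n^{-1/2}$, the kernels
$\kk_n(\xi,\eta)=w(0)\,n^{-\gamma}K_n(\delta_r\xi,\delta_r\eta)$ converge locally
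uniformly on $\C^d\times\C^d$ to
\begin{equation}\label{eq:k}
\kk(\xi,\eta)=\frac1{2\pi^d}\int_{\tau_-}^{\tau_+}(2t)^\iota\det A_t\;
\e^{t(\xi_1+\bar\eta_1)+A_t(\xi',\eta')}\diff t .
\end{equation}
The limit is the same if the rescaling is centered at points $b_n\in\Sigma$
tending to $z_0$, in the sense of Subsection~\ref{ss:proof}.
\end{thm}

\begin{rem}
(a) Suppose that $\varphi$ is smooth with positive curvature, $E$ is the closure
of a $C^2$ domain, and $\mu$ is a volume form on $E$. Then (i) is standard
\cite[Section~1]{BBW}, (iii) holds with $\psi=\varphi$, and $\tau_-=0$. So the
scaling limit of \cite{Berman} exists at every boundary point, along the full
sequence, and with no compatibility or curvature condition on the boundary. The
upper limit of integration in \cite{Berman} is $\sup\{t:A_t\ge0\}$. In general
it has to be replaced by the nonlocal quantity $\tau_+$.

(b) For $d=\iota=1$ and $\tau_-=0$, \eqref{eq:k} is the hard edge kernel of
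\cite{Lub,CW}.

(c) Some condition on the hull is needed in Theorem~\ref{thm:poly}, since $V$
vanishes near an interior point of the hull. We make no claim where (iii) fails,
and we do not obtain a rate of convergence.
\end{rem}

\subsection{The main ideas}
The method of \cite{HW} has three steps. The measure is disintegrated along a
family of curves, chosen so that the same functions are orthogonal on all of
them. These functions, the quasipolynomials, are only defined near the boundary,
so they are next corrected by solving a $\dbar$-equation. Finally, a
Bernstein--Walsh lemma gives pointwise control.

Our proof resembles this scheme, but we ask for a foliation only near $z_0$ and only to
leading order. In the variable $\xi$, its leaves are the lines
\[
\Gamma_{x,\xi'}=\{(x+\imag y,\xi'):\ y\in\R\}.
\]
The waves $\e^{t\xi_1}$ are orthogonal on all of these at once, and they take
the place of the powers of the conformal mapping. Two things must be shown. The
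frequencies $t$ which global sections can produce on a leaf must fill an
interval, and this interval must be the same for all leaves and at all small
scales. This is the content of the key lemma (Lemma~\ref{lem:key}). To prove it,
we transport $\hphi$ along $\Sigma$ by affine maps, and absorb the error in a
small multiple of a strict subsolution.

Translating an envelope is an idea of Walsh \cite{Walsh} and of Bedford and
Taylor \cite{BT}. The use of normal families with the Paley--Wiener theorem for
the upper bound, and of peak functions for the lower bound, follows the planar
argument of \cite{CW}; see also \cite{AKM,Berman}. The localization in
Proposition~\ref{prop:BW} is a psh version of the use of fast decreasing
polynomials in \cite{Totik}.

\subsection{Outline}
Section~\ref{s:prel} contains the potential theory and the $\dbar$-estimates. In
Section~\ref{s:limit} we state the key lemma and derive Theorem~\ref{thm:main}
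from it. Section~\ref{s:appl} treats polynomials and their zeros. The key lemma
is proved in Section~\ref{s:fol}, using only Section~\ref{s:prel}.

\subsection{Notation and conventions}
Hermitian forms are linear in the first argument, and $A(\xi')=A(\xi',\xi')$.
For $d=1$ the variable $z'$ is absent and $\det A_t=1$. We put
\[
R=\hphi-\varphi,\qquad
\rho^\sharp=|\rho|\ \ (\iota=0),\qquad \rho^\sharp=\max\{\rho,0\}\ \ (\iota=1).
\]
For a function $F$ near $0$, we write $F_r=r^{-2}F\circ\delta_r$. By Taylor's
formula,
\begin{equation}\label{eq:C2}
\rho_r\to\rho_0,\qquad\varphi_r\to\varphi_0:=A(\xi')
\qquad\text{in }C^2_{\rm loc}(\C^d)\text{ as }r\to0 .
\end{equation}
The symbol $\Ordo(n^{-\infty})$ means $\Ordo(n^{-N})$ for every $N$.

\section{Preliminaries}\label{s:prel}

\subsection{The extremal metric and a comparison principle}\label{ss:ext}
For $s\in H^0(X,L^n)$, the metric $n^{-1}\log|s|^2$ is psh. This gives the
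Bernstein--Walsh inequality
\begin{equation}\label{eq:BW}
|s|^2\le\e^{n\hphi}\sup_E|s|^2\e^{-n\varphi}.
\end{equation}
We recall some standard facts \cite[Section~1]{BBW}. A set $E$ as in (ii) is not
pluripolar, so $\hphi$ is bounded and its upper regularization $\hphi^*$ is psh.
Since $L$ is ample, $\hphi$ is a supremum of continuous competitors. Hence
$\hphi$ is continuous as soon as $\hphi^*\le\varphi$ on $E$, and it is then a
competitor itself.

\begin{lem}\label{lem:comp}
Assume that $\hphi$ is continuous. Let $D$ be a relatively compact open subset
of a chart, and let $v$ be psh near $\overline D$. If $v\le\varphi$ on $E\cap D$
and $v\le\hphi$ on $\partial D$, then $v\le\hphi$ in $D$.
\end{lem}

\begin{proof}
The metric which equals $\max\{v,\hphi\}$ in $D$ and $\hphi$ elsewhere is a
competitor.
\end{proof}

\subsection{A barrier and a mass estimate}
The next two lemmas use only condition (ii).

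\begin{lem}\label{lem:barrier}
There is a constant $C_1$ such that $R\le C_1\rho^\sharp$ near $0$.
\end{lem}

\begin{proof}
Let $\Delta_1=\partial_{z_1}\dbar_{z_1}$. Since $\partial_{z_1}\rho(0)=1$, we may
choose $\Lambda$ large, and then a neighborhood of $0$ so small that
$\Lambda|\rho|\le1$ and $\Delta_1(\pm\rho-\Lambda\rho^2)\le-1$ there. For
$a\in\Sigma$ near $0$, this neighborhood contains a disc
$D_a=\{(z_1,a'):|z_1-a_1|<r_1\}$ of fixed radius. Consider on $D_a$ the function
\[
\varphi+\Lambda_1|z_1-a_1|^2+\Lambda_2(|\rho|-\Lambda\rho^2).
\]
If $\Lambda_1$ is large, it majorizes every competitor on $\partial D_a$ and on
$D_a\cap\Sigma$. If $\Lambda_2$ is then large, it is superharmonic on
$D_a\setminus\Sigma$. Hence it majorizes $\hphi$ on $D_a$. Each $z$ near $0$ lies
in some $D_a$ with $|z_1-a_1|\le C|\rho(z)|$, so $R\le C_1|\rho|$. Finally,
$R\le0$ on $E$.
\end{proof}

\begin{lem}\label{lem:mass}
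Let $U=\{|z|<r_0\}$ be a sufficiently small ball, let
$\Phi\in C^2(\overline U)$, and let $C_0>0$. Suppose that $s$ is holomorphic in
$U$, and that for some $a\in E$ with $|a|\le r_0/2$,
\[
|s(a)|^2\e^{-n\Phi(a)}=M,\qquad
|s|^2\e^{-n\Phi}\le M\e^{C_0n\rho^\sharp}\quad\text{in }U .
\]
Then $\int_U|s|^2\e^{-n\Phi}\diff\mu\ge c_0Mn^{-\gamma}$ for large $n$. Here
$c_0>0$ depends only on the data, on $C_0$, and on a bound for $\|\Phi\|_{C^2}$.
\end{lem}

\begin{proof}
We use the affine coordinates $\zeta_1=n\,\partial\rho(a)(z-a)$ and
$\zeta'=\sqrt n\,(z'-a')$. For $|\zeta|\le1$,
\[
n\rho=n\rho(a)+2\Re\zeta_1+\Ordo(|\zeta|^2),\qquad
n\Phi=2\Re q+\Ordo(|\zeta|^2),
\]
where $q$ is complex affine. In particular $n\rho^\sharp=\Ordo(1)$. So the
holomorphic function $M^{-1/2}s\,\e^{-q}$ is uniformly bounded for
$|\zeta|\le1$, and it has modulus $1$ at $\zeta=0$. By the Cauchy estimates, its
modulus exceeds $\frac12$ on a ball $\{|\zeta|\le c_1\}$ with $c_1$ small and
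fixed.

If $\iota=1$, the part of $E$ in this ball contains a fixed open set of values
of $\zeta$. If $\iota=0$, its projection to the variables $(\Im\zeta_1,\zeta')$
contains a fixed ball. In both cases its $\mu$-measure is at least a constant
times $n^{-\gamma}$.
\end{proof}

\subsection{Transport along the boundary}\label{ss:transport}
We now assume admissibility. On $\Sigma$, the function $\psi-\varphi$ has the
local maximum $0$ at the origin. Hence
$\diff(\psi-\varphi)(0)=t_0\,\diff\rho(0)$ for some real $t_0$, and the Hessian
of $\psi-\varphi-t_0\rho$ at $0$ is nonpositive on the tangent space of $\Sigma$.
As $\psi$ is strictly psh, $A_{t_0}$ is positive definite.

We fix a ball $U=\{|z|<r_0\}$ so small that the above lemmas apply on $2U$ and
$\partial\rho/\partial\Re z_1\ge1$ there. We also fix $c>0$ so that
$\sigma=\psi-c|z|^2$ is psh near $\overline U$. Then
\begin{equation}\label{eq:sigma}
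\sigma\le\hphi-c|z|^2,\qquad|\sigma-\varphi-t_0\rho|\le C|z|^2
\qquad\text{on }\overline U .
\end{equation}

For $a,b$ near $0$, let $\Theta(z)=b+J(z-a)$. Here $J$ is the complex linear map
which preserves $z'$ and satisfies $\partial\rho(b)\circ J=\partial\rho(a)$. Let
$\ell$ be the real affine function for which $\varphi\circ\Theta-\ell-\varphi$
and its gradient vanish at $a$. As $a,b\to0$, we have $\Theta\to\mathrm{id}$ and
$\ell\to0$, and the second derivatives of $\rho\circ\Theta-\rho$ and
$\varphi\circ\Theta-\varphi$ tend to $0$ uniformly on $\overline U$. Therefore
\begin{equation}\label{eq:Theta}
|\rho\circ\Theta-\rho|\le|\rho(b)-\rho(a)|+\vartheta|z-a|^2,\qquad
|\varphi\circ\Theta-\ell-\varphi|\le\vartheta|z-a|^2
\end{equation}
on $\overline U$, where $\vartheta\to0$ as $a,b\to0$.

\begin{lem}\label{lem:transport}
Let $0<\ve<\frac12$, and put $m=C_1|\rho(b)-\rho(a)|+\ve c|a|^2$. If $a$ and $b$
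are sufficiently close to $0$, then
\[
(1-\ve)(\hphi\circ\Theta-\ell-m)+\ve\sigma\le\hphi\qquad\text{in }U .
\]
\end{lem}

\begin{proof}
The left-hand side, which we call $v$, is psh near $\overline U$. On $E\cap U$
we have $\rho^\sharp\circ\Theta\le|\rho\circ\Theta-\rho|$. So if
$2(C_1+1)\vartheta\le\ve c$, then Lemma~\ref{lem:barrier} and \eqref{eq:Theta}
give
\[
\hphi\circ\Theta-\ell\le\varphi+m+\ve c|z|^2\qquad\text{on }E\cap U .
\]
By \eqref{eq:sigma}, it follows that $v\le\varphi$ there. On $\partial U$, the
continuity of $\hphi$ gives $v\le\hphi+\ordo(1)-\ve cr_0^2\le\hphi$. Now apply
Lemma~\ref{lem:comp}.
\end{proof}

\subsection{\texorpdfstring{}{}$\dbar$-methods}
Fix a K\"ahler form $\omega$ on $X$. We use the H\"ormander--Demailly estimate
\cite{Dem} in the following form. Let $\Psi$ be a continuous psh metric on $L$,
let $n$ be large, and let $F$ be a smooth section of $L^n$. Then there is a
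smooth section $u$ with $\dbar u=\dbar F$ and
\begin{equation}\label{eq:Horm}
\int_X|u|^2\e^{-n\Psi}\omega^d\le C\int_X|\dbar F|^2\e^{-n\Psi}\omega^d ,
\end{equation}
where $C$ depends on $\Psi$ only through a bound for $|\Psi-\varphi|$. Indeed,
take a smooth positively curved metric $\varphi_*$ and an integer $n_0$ such
that $n_0$ times its curvature exceeds $\omega-\operatorname{Ric}\omega$. The
standard estimate then applies to the weight $(n-n_0)\Psi+n_0\varphi_*$.

We also need a consequence of the Bochner--Martinelli formula. If $u$ is $C^1$
on the ball $\mathbb B\subset\C^d$ with center $a$ and radius $\epsilon$, then
\begin{equation}\label{eq:BM}
|u(a)|^2\le C\Big(\epsilon^{-2d}\int_{\mathbb B}|u|^2\diff\lambda
+\epsilon^2\sup_{\mathbb B}|\dbar u|^2\Big).
\end{equation}

\section{Existence of the scaling limit}\label{s:limit}

\subsection{The local orthogonal foliation}
Part (a) of the key lemma says that, to leading order, $R$ is constant on each
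leaf $\Gamma_{x,\xi'}$ and harmonic in $\xi_1$ on both sides of $\Sigma$, with
slopes that do not depend on $\xi'$. Part (c) says that the intermediate slopes
are realized by subsolutions.

\begin{lem}\label{lem:key}
Assume admissibility. There are real numbers $\tau_-\le t_0\le\tau_+$ with the
following properties.
\begin{enumerate}[\rm(a)]
\item $R_r\to\max\{\tau_-\rho_0,\tau_+\rho_0\}$ locally uniformly as $r\to0$.
\item $A_t>0$ for $\tau_-<t<\tau_+$. If $\iota=1$, then $\tau_-\ge0$.
\item For $t\in(\tau_-,\tau_+)\setminus\{t_0\}$ and $\kappa>0$, there are
positive constants $c'$ and $C$, and a continuous psh function $v$ near $0$,
such that
\[
\varphi+t\rho-\kappa|z'|^2-C|z_1|^2\le v\le\hphi-c'|z|^2 .
\]
\end{enumerate}
\end{lem}

The proof is postponed to Section~\ref{s:fol}. By (a), these numbers are the
limits $\tau_\pm$ of Theorem~\ref{thm:main}. In the rest of this section,
$r=n^{-1/2}$.

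\subsection{Disintegration along the leaves}
If $\iota=0$, let $\nu$ be the measure $\diff\Im\xi_1\,\diff\lambda(\xi')$ on
$\{\rho_0=0\}$. If $\iota=1$, let $\nu$ be Lebesgue measure on $\{\rho_0<0\}$.
Near $0$, the hypersurface $\Sigma$ is a $C^2$ graph over the variables
$(\Im z_1,z')$, with zero slope at the origin. Together with \eqref{eq:C2}, this
shows that
\begin{equation}\label{eq:nu}
\nu_n:=w(0)^{-1}n^\gamma(\delta_r^{-1})_*(\mu|_U)\to\nu\qquad\text{vaguely}.
\end{equation}
Moreover, $\nu_n$ has bounded density with respect to
$\diff\Im\xi_1\,\diff\lambda(\xi')$ or $\diff\lambda(\xi)$, respectively. We
write $\|f\|_0^2=\int|f|^2\e^{-A(\xi')}\diff\nu$.

Consider a superposition of waves,
\begin{equation}\label{eq:wave}
f(\xi)=\int_{\tau_-}^{\tau_+}H(t,\xi')\,\e^{t\xi_1}\diff t .
\end{equation}
On each leaf, Plancherel's theorem gives
$\int_{\Gamma_{x,\xi'}}|f|^2\diff y=2\pi\int|H(t,\xi')|^2\e^{2tx}\diff t$. If
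$\iota=0$ we put $x=-B(\xi')/2$, and if $\iota=1$ we integrate over
$x<-B(\xi')/2$. Integrating also in $\xi'$, we find that
\begin{equation}\label{eq:disint}
\|f\|_0^2=2\pi\int_{\tau_-}^{\tau_+}\int_{\C^{d-1}}
|H(t,\xi')|^2\e^{-A_t(\xi')}\diff\lambda(\xi')\,\frac{\diff t}{(2t)^\iota}.
\end{equation}
The inner integral is the squared norm of a Fock space. Its reproducing kernel
is $\pi^{1-d}\det A_t\,\e^{A_t(\xi',\eta')}$.

\begin{lem}\label{lem:PW}
Let $f$ be entire on $\C^d$, with $\|f\|_0\le1$. Suppose that for each $\ve>0$
there is a locally bounded function $C_\ve(\xi')$ such that
\[
|f(x+\imag y,\xi')|\le C_\ve(\xi')
\exp\big(\max\{\tau_-x,\tau_+x\}+\ve|x|\big).
\]
Then $|f(\xi)|^2\le\kk(\xi,\xi)$ for all $\xi$.
\end{lem}

\begin{proof}
For almost every $\xi'$, the function $f(\cdot,\xi')$ is square integrable on
some vertical line. By the Paley--Wiener theorem, it has the form
\eqref{eq:wave} with $H(\cdot,\xi')\in L^2$. So \eqref{eq:disint} holds, and
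$H\in L^2_{\rm loc}$.

Now $H$ is the Fourier transform in $y$ of $f(\imag y,\xi')$. The latter
function is holomorphic in $\xi'$, and it is bounded for $\xi'$ in compact sets.
Hence $\dbar_{\xi'}H=0$ in the sense of distributions, and $H(t,\cdot)$ is
entire for almost every $t$. The Fock space estimate gives
\[
|H(t,\xi')|^2\le\pi^{1-d}\det A_t\,\e^{A_t(\xi')}
\int|H(t,\cdot)|^2\e^{-A_t}\diff\lambda .
\]
It follows that both sides of \eqref{eq:wave} are continuous, so they agree
everywhere. The Cauchy--Schwarz inequality in $t$ and \eqref{eq:disint} finish
the proof.
\end{proof}

\subsection{A localized Bernstein--Walsh lemma}
The Bernstein--Markov property loses a factor $\e^{\ordo(n)}$. We remove this
loss near $z_0$. For $0<\ve<\frac12$, put
\[
\varphi^\ve=\frac{\varphi-\ve\sigma}{1-\ve}
=\varphi+\frac{\ve}{1-\ve}(\varphi-\sigma).
\]
By \eqref{eq:sigma}, $\varphi^\ve\ge\varphi+\ve c|z|^2$ on $E\cap\overline U$.

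\begin{prop}\label{prop:BW}
For large $n$, every $s\in H^0(X,L^n)$ with $\|s\|=1$ satisfies
\[
|s|^2\le C_\ve\,n^\gamma\exp\Big(n\varphi^\ve+\frac{nR}{1-\ve}\Big)
\qquad\text{in }U .
\]
\end{prop}

\begin{proof}
Let $M$ be the larger of $1$ and
$\max_{E\cap\overline U}|s|^2\e^{-n\varphi^\ve}$. The psh function
\[
v=\frac{1-\ve}{n}\log\frac{|s|^2}{M}+\ve\sigma
\]
is at most $\varphi$ on $E\cap U$. By (i), \eqref{eq:BW} and \eqref{eq:sigma},
we have $v\le\hphi+\ordo(1)-\ve cr_0^2$ on $\partial U$. So for large $n$,
Lemma~\ref{lem:comp} gives $v\le\hphi$ in $U$. This is the asserted bound with
$M$ in place of $C_\ve n^\gamma$.

It remains to estimate $M$. If $M>1$, it is attained at a point
$a\in E\cap\overline U$. By (i), $M\le\e^{\ordo(n)-n\ve c|a|^2}$, so
$|a|\le r_0/2$ for large $n$. By Lemma~\ref{lem:barrier} and the bound just
obtained, Lemma~\ref{lem:mass} applies with $\Phi=\varphi^\ve$ and $C_0=2C_1$.
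Since $\varphi^\ve\ge\varphi$ on $E\cap U$, it gives
$1=\|s\|^2\ge c_0Mn^{-\gamma}$.
\end{proof}

\begin{cor}\label{cor:upper}
The kernels $\kk_n$ are locally uniformly bounded, and
$\limsup_n\kk_n(\eta,\eta)\le\kk(\eta,\eta)$ for every $\eta$.
\end{cor}

\begin{proof}
Let $\|s_n\|=1$, and put $f_n=(w(0)n^{-\gamma})^{1/2}s_n\circ\delta_r$. By
Proposition~\ref{prop:BW}, \eqref{eq:sigma} and Lemma~\ref{lem:key}(a),
\[
\log|f_n|^2\le C_\ve'+A(\xi')+\frac{\max\{\tau_-\rho_0,\tau_+\rho_0\}}{1-\ve}
+C\ve\big(|\rho_0|+|\xi'|^2\big)+\ordo(1)
\]
locally uniformly. By the extremal property of $K_n$ and the Cauchy--Schwarz
inequality, the first claim follows.

Any subsequential limit $f$ of the $f_n$ satisfies the growth condition of
Lemma~\ref{lem:PW}. Since $\int|f_n|^2\e^{-\varphi_r}\diff\nu_n\le1$, we get
$\|f\|_0\le1$ from \eqref{eq:nu}. Hence $|f(\eta)|^2\le\kk(\eta,\eta)$. Choosing
$s_n$ extremal at $\delta_r\eta$ gives the second claim.
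\end{proof}

\subsection{The quasipolynomials}
For the lower bound we may assume that $\tau_-<\tau_+$. Fix $\eta\in\C^d$, and
fix numbers $t^\pm\ne t_0$ with $\tau_-<t^-<t^+<\tau_+$. Let
$\theta\not\equiv0$ be a smooth function supported in $(t^-,t^+)$, with
$0\le\theta\le1$. Put
\[
f(\xi)=\frac1{2\pi^d}\int\theta(t)(2t)^\iota\det A_t\;
\e^{t(\xi_1+\bar\eta_1)+A_t(\xi',\eta')}\diff t .
\]
By \eqref{eq:disint}, $\|f\|_0^2$ is given by the same integral as $f(\eta)$,
with $\theta^2$ in place of $\theta$. Hence
\begin{equation}\label{eq:ratio}
|f(\eta)|^2/\|f\|_0^2\ge f(\eta).
\end{equation}
Our quasipolynomials are the local sections $F_n=f\circ\delta_r^{-1}$. We use
them on the polydiscs
\[
W_n=\big\{|z_1|\le2n^{-3/4},\ |z'|\le2n^{-3/8}\big\}.
\]

\begin{lem}\label{lem:quasi}
There are a ball $U'$ about $0$ with $2U'\subset U$, a constant $c_2>0$, and a
continuous psh metric $\Psi\le\hphi$ with $\Psi=\hphi-c_2$ off $U'$, such that
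for every $N$ and all large $n$,
\[
|F_n(z)|^2\e^{-n\Psi(z)}\le C_N(1+|\xi|)^{-N},\qquad z=\delta_r\xi\in W_n .
\]
\end{lem}

\begin{proof}
Choose $\kappa>0$ with $A_{t^\pm}(\xi')\ge3\kappa|\xi'|^2$. Let $v^\pm$ be the
functions of Lemma~\ref{lem:key}(c) for $t^\pm$, with a common constant $c'$,
defined near the closure of a ball $U'$ of radius $r'$. Put $c_2=c'r'^2$. Let
$\Psi=\max\{v^-,v^+,\hphi-c_2\}$ in $U'$, and $\Psi=\hphi-c_2$ elsewhere. This
metric is continuous and psh, because $v^\pm\le\hphi-c_2$ on $\partial U'$.

On $W_n$ we have $n|z_1||z|=\Ordo(n^{-1/8})$. So for large $n$, Taylor's formula
gives
\[
nv^\pm\ge2t^\pm\Re\xi_1+A_{t^\pm}(\xi')-2\kappa|\xi'|^2-1
\ge2t^\pm\Re\xi_1+\kappa|\xi'|^2-1 .
\]
On the other hand, repeated integration by parts in $t$ shows that
\[
|f(\xi)|^2\le C_N(1+|\xi_1|)^{-N}\e^{C|\xi'|}\max_\pm\e^{2t^\pm\Re\xi_1}.
\]
The two estimates combine to give the assertion.
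\end{proof}

\subsection{Correction of the quasipolynomials}

\begin{prop}\label{prop:lower}
For every $\eta$, we have $\liminf_n\kk_n(\eta,\eta)\ge\kk(\eta,\eta)$.
\end{prop}

\begin{proof}
Let $\chi_n(z)=\chi(n^{3/4}z_1,n^{3/8}z')$. Here $\chi$ is a smooth cut-off
function which equals $1$ on $\{|z_1|\le1,|z'|\le1\}$ and is supported in the
double of this set. On $E$ we have $\Psi\le\varphi$. So Lemma~\ref{lem:quasi}
provides the domination needed to pass to the limit by \eqref{eq:nu}, and
\begin{equation}\label{eq:normF}
\|\chi_nF_n\|^2=w(0)\,n^{-\gamma}\big(\|f\|_0^2+\ordo(1)\big).
\end{equation}
On the support of $\dbar\chi_n$ we have $|\xi|\ge n^{1/8}$, so that
$|\dbar(\chi_nF_n)|^2\e^{-n\Psi}=\Ordo(n^{-\infty})$ uniformly. By
\eqref{eq:Horm}, there is a section $u_n$ such that $s_n=\chi_nF_n-u_n$ is
holomorphic on $X$ and
\[
\int_X|u_n|^2\e^{-n\Psi}\omega^d=\Ordo(n^{-\infty}).
\]

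We claim that $|u_n(a)|^2\e^{-n\varphi(a)}=\Ordo(n^{-\infty})$, uniformly for
$a\in E\cup\{\delta_r\eta\}$. Suppose first that $a\in2U'$. Then
$\rho^\sharp(a)=\Ordo(1/n)$. By Lemma~\ref{lem:barrier}, we have
$\Psi\le\hphi\le\varphi(a)+C/n$ on the ball of radius $1/n$ about $a$, and
\eqref{eq:BM} applies. Suppose next that $a\in E\setminus2U'$. By uniform
continuity, there is a coordinate ball of fixed radius about $a$, disjoint from
$U'$, on which $\Psi=\hphi-c_2\le\varphi(a)$. There $u_n$ is holomorphic, and
\eqref{eq:BM} applies again. This proves the claim.

Consequently, \eqref{eq:normF} holds for $s_n$ as well, and
$s_n(\delta_r\eta)\to f(\eta)$. By the extremal property of $K_n$ and
\eqref{eq:ratio}, $\liminf_n\kk_n(\eta,\eta)\ge f(\eta)$. Finally, $f(\eta)$
tends to $\kk(\eta,\eta)$ as $t^\pm\to\tau_\pm$ and $\theta$ increases to $1$.
\end{proof}

\subsection{Proof of the main theorem}\label{ss:proof}
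We first define the rescaling about a point $b\in\Sigma$ near $0$. Take $\Theta$
and $\ell$ from Subsection~\ref{ss:transport}, with $a=0$. We use $\Theta$ as a
new chart, and change the frame so as to subtract $\ell$ from all metrics. The
data become
\[
\rho^b=\rho\circ\Theta,\qquad\varphi^b=\varphi\circ\Theta-\ell,\qquad
\hphi^b=\hphi\circ\Theta-\ell,
\]
and $\kk_n$ is formed in this chart and frame.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The claims about $\tau_\pm$ and $A_t$ are contained in Lemma~\ref{lem:key}. By
Corollary~\ref{cor:upper} and Proposition~\ref{prop:lower}, the $\kk_n$ form a
normal family, and every limit agrees with $\kk$ on the diagonal. An entire
function of $(\xi,\bar\eta)$ is determined by its diagonal values, so
$\kk_n\to\kk$.

Now let $b=b_n\to0$ in $\Sigma$. We check that the inputs of the two bounds
remain valid, with constants independent of $n$. The differences $\rho^b-\rho$
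and $\varphi^b-\varphi$ vanish to second order at $0$ and tend to $0$ in
$C^2(\overline U)$. So \eqref{eq:C2}, \eqref{eq:nu} and the second estimate in
\eqref{eq:sigma} persist. Lemmas~\ref{lem:barrier} and \ref{lem:mass} are
already uniform near $0$.

Next, Lemma~\ref{lem:transport} gives $(1-\ve)\hphi^b+\ve\sigma\le\hphi$ for
large $n$. As $\ve$ is arbitrary,
\[
(\hphi^b-\varphi^b)_r\le\max\{\tau_-\rho_0,\tau_+\rho_0\}+\ordo(1)
\]
locally uniformly. This is the only part of Lemma~\ref{lem:key}(a) that was
used.

Finally, let $v$ be psh near a closed ball about $0$, with
$v\le\hphi-c'|z|^2$. On the transported set $\Theta^{-1}(E)$, we have
$\rho^\sharp=\ordo(1)|z|^2$ by \eqref{eq:Theta}. So Lemma~\ref{lem:barrier}
gives $v+\frac12c'|z|^2\le\varphi^b$ there, for large $n$. On the boundary
sphere, $v+\frac12c'|z|^2\le\hphi^b$ by continuity. Lemma~\ref{lem:comp} then
shows that $v\le\hphi^b-\frac12c'|z|^2$ in the ball. Thus the same functions
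$\sigma$ and $v^\pm$ serve for all large $n$, once $c$ and $c'$ are halved. The
proofs of Corollary~\ref{cor:upper} and Proposition~\ref{prop:lower} now apply
without change.
\end{proof}

\section{Applications to polynomials}\label{s:appl}

\subsection{The Christoffel function}
We take $X=\mathbb P^d$ and $L=\mathcal O(1)$, so that $H^0(X,L^n)$ is the space
of polynomials of degree at most $n$. Let $\varphi$ be a continuous metric which
vanishes near $\overline\Omega$ in the standard frame. Put $E=\partial\Omega$ if
$\iota=0$, and $E=\overline\Omega$ if $\iota=1$. By the maximum principle,
$\hphi=2V$ in both cases.

\begin{proof}[Proof of Theorem~\ref{thm:poly}]
We verify admissibility. Condition (ii) holds at every boundary point. So
Lemma~\ref{lem:barrier} gives $\hphi^*\le0$ on $E$, and $\hphi$ is continuous by
Subsection~\ref{ss:ext}. A polynomial $p$ of degree at most $n$ attains
$M=\max_{\overline\Omega}|p|^2$ on $\partial\Omega$. By \eqref{eq:BW},
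Lemmas~\ref{lem:barrier} and \ref{lem:mass}, and compactness,
$M\le Cn^\gamma\|p\|^2$. This proves (i).

For (iii), choose a strictly psh defining function $\rho$ near $z_0$. Take a
small ball $D$ about $z_0$, on whose closure the hull coincides with
$\overline\Omega$. Take $\epsilon>0$ so that
$\tilde\rho=\rho-\epsilon|z-z_0|^2$ is strictly psh near $\overline D$. The
compact set $\partial D\cap\{\tilde\rho\ge0\}$ is disjoint from the hull, so $V$
has a positive lower bound there. Elsewhere on $\partial D$ we have
$\tilde\rho<0\le V$. Hence $c_3\tilde\rho\le\hphi$ on $\partial D$ for some
$c_3>0$, and then in $D$ by Lemma~\ref{lem:comp}. So (iii) holds with
$\psi=c_3\tilde\rho$, and $t_0>0$.

Normalize $\rho$ so that $|\nabla\rho(z_0)|=2$, and choose the coordinates of
Theorem~\ref{thm:main} with unitary differential at $z_0$. Then $A=0$ and
$\det B=\mathcal L(z_0)$. Since $V=0$ on $\Omega$, we have $\tau_-=0$. By
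Lemma~\ref{lem:key}(a), the normal derivative $\tau(z_0)$ exists and equals
$\tau_+\ge t_0>0$. Evaluating \eqref{eq:k} at the origin gives \eqref{eq:chr}.
Passing to the coordinates $(\tau z_1,(\tau B)^{1/2}z')$ and replacing $t$ by
$\tau t$, we get \eqref{eq:univ}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:chr}]
Theorem~\ref{thm:poly} applies at every $z_0\in\partial\Omega$. By the last part
of Theorem~\ref{thm:main}, $n^{-\gamma}K_n(b_n,b_n)$ tends to the right-hand
side of \eqref{eq:chr} whenever $b_n\to z_0$ in $\partial\Omega$. On a compact
space, this implies that the limit is continuous and the convergence uniform.
For $\iota=0$, a comparison with \eqref{eq:BBW} identifies $\mu_{\rm eq}$.
\end{proof}

\subsection{Zeros of random polynomials}

\begin{proof}[Proof of Corollary~\ref{cor:zeros}]
By \eqref{eq:univ}, the covariances converge and are locally bounded. The
functions are Gaussian, so their finite-dimensional distributions converge.
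Tightness follows from Montel's theorem, because the expected $L^2$-norm on each
ball is bounded.

The expected measure of common zeros is
$\big(\frac{\imag}{2\pi}\partial\dbar\log K_n(z,z)\big)^d$; see \cite{BS}. The
convergence in \eqref{eq:univ} holds with all derivatives, and the limit on the
diagonal is $\gamma\,\e^{G(h)}>0$. It remains to note that the complex Hessian
of $G(2\Re\xi_1+|\xi'|^2)$ has determinant $G''(h)G'(h)^{d-1}$.
\end{proof}

\section{Construction of the local orthogonal foliation}\label{s:fol}

\subsection{Blow-up profiles}
Let $I=\{t\in\R:A_t>0\}$. This is an open interval containing $t_0$, and so its
closure is $\{t:A_t\ge0\}$. We call $g:\R\to\R$ a \emph{profile} if
$R_r\to g\circ\rho_0$ locally uniformly along some sequence $r\to0$.

\begin{lem}\label{lem:profile}
Every sequence $r\to0$ has a subsequence which defines a profile. Each profile
$g$ is $C_1$-Lipschitz and satisfies
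\[
g(0)=0,\qquad g(h)\ge t_0h,\qquad g(h)/h\in\overline I\quad(h\ne0).
\]
If $\iota=1$, then $g(h)\le0$ for $h<0$.
\end{lem}

\begin{proof}
We evaluate the inequality of Lemma~\ref{lem:transport} at $z=a$. Since
$\Theta(a)=b$ and $\ell(a)=\varphi(b)-\varphi(a)$, it reads
\[
(1-\ve)(R(b)-m)+\ve(\sigma-\varphi)(a)\le R(a).
\]
By Lemma~\ref{lem:barrier} and \eqref{eq:sigma}, it follows that
\[
R(b)-R(a)\le C_1|\rho(b)-\rho(a)|
+C\ve\big(|\rho(a)|+|\rho(b)|+|a|^2\big),
\]
with $C$ independent of $\ve$. Put $a=\delta_r\xi$ and $b=\delta_r\eta$, and
divide by $r^2$. As $\ve$ is arbitrary,
\[
|R_r(\eta)-R_r(\xi)|\le C_1|\rho_0(\eta)-\rho_0(\xi)|+\ordo(1)\qquad(r\to0),
\]
uniformly on compact sets. Also $R_r(0)=0$, by (iii). A diagonal argument gives
a subsequence along which $R_r(h/2,0)$ converges for all rational $h$. By the
last estimate, $R_r$ then converges locally uniformly to a $C_1$-Lipschitz
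function of $\rho_0$.

We now evaluate at the points $\xi=(h/2,0)$. There, \eqref{eq:sigma} gives
$g(h)\ge t_0h$. If $\iota=1$ and $h<0$, then $\delta_r\xi\in E$ for small $r$,
so $g(h)\le0$.

Finally, $A(\xi')+g(\rho_0(\xi))$ is psh, being a limit of the functions
$\hphi_r$. Suppose that $g'(h)=t$ exists. The restriction of this psh function
to $\xi_1=h/2$ is $g(h)+A_t(\xi')+\ordo(|\xi'|^2)$. The mean value inequality on
small circles about $\xi'=0$ shows that $A_t\ge0$. So $g'\in\overline I$ almost
everywhere, and the same holds for the average $g(h)/h$.
\end{proof}

\subsection{Gluing across a slab}
The next lemma turns information at one scale into information at all smaller
scales.

\begin{lem}\label{lem:glue}
Let $t\in I$, with $t>0$ if $\iota=1$. Suppose that there are a profile $g$ and
numbers $h_-<0<h_+$ with $g(h_\pm)>th_\pm$. Then for each $\kappa>0$ there is a
strictly psh $C^2$ function $v$ near $0$ such that
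\[
\varphi+t\rho-\kappa|z'|^2-C|z_1|^2\le v\le\hphi .
\]
\end{lem}

\begin{proof}
We may assume that $A_t(\xi')\ge2\kappa|\xi'|^2$. For $r\ge0$, put
\[
Y^r=\varphi_r+t\rho_r+\beta\,(2\rho_r^2-|\xi_1|^2)-\kappa|\xi'|^2 ,
\]
and consider the bounded slab
\[
D=\big\{h_-<\rho_0<h_+,\ |\xi'|<N_1,\ |\Im\xi_1|<N_2\big\}.
\]
We choose $N_1$, $\beta$, $N_2$ and $r$, in this order. Let
$\Lambda=1+\max_{h_-\le h\le h_+}\big(th+2h^2-g(h)\big)$.

\smallskip
\noindent{\sc Step 1.} Choose $N_1$ so that $\kappa N_1^2>\Lambda$.

\smallskip
\noindent{\sc Step 2.} The complex Hessian of $Y^0$ at $\xi$, applied to a
vector $y$, equals
\[
A_t(y')-\kappa|y'|^2
+\beta\big(4|\partial\rho_0(y)|^2+4\rho_0B(y')-|y_1|^2\big).
\]
Since $y_1=\partial\rho_0(y)-B(y',\xi')$, on $\overline D$ this is at least
\[
(\kappa-C\beta)|y'|^2+2\beta|\partial\rho_0(y)|^2 ,
\]
where $C$ does not depend on $N_2$. Choose $\beta\in(0,1)$ so small that
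$C\beta<\kappa$ and $th_\pm+2\beta h_\pm^2<g(h_\pm)$. If $\iota=1$, we also
require that $2\beta(|h_-|+1)<t$.

\smallskip
\noindent{\sc Step 3.} Choose $N_2$ so that $\beta N_2^2>\Lambda$. Then $Y^0$ is
strictly psh on $\overline D$. Moreover, $Y^0<A+g\circ\rho_0$ on $\partial D$.
This holds on the faces $\rho_0=h_\pm$ by Step~2, and on the other faces by the
choice of $N_1$ and $N_2$.

\smallskip
\noindent{\sc Step 4.} Let $r$ be a sufficiently small member of the sequence
which defines $g$. By \eqref{eq:C2}, $Y^r$ is strictly psh near $\overline D$,
and $Y^r<\hphi_r$ on $\partial D$. We also have $Y^r\le\varphi_r$ on
$D\cap\delta_r^{-1}(E)$. For $\iota=0$, this is because $\rho_r=0$ there. For
$\iota=1$, we have $h_--1\le\rho_r\le0$ there, so that
$t\rho_r+2\beta\rho_r^2\le0$.

\smallskip
By Lemma~\ref{lem:comp}, the function
\[
v=r^2Y^r\circ\delta_r^{-1}
=\varphi+t\rho+\beta r^{-2}(2\rho^2-|z_1|^2)-\kappa|z'|^2
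\]
is at most $\hphi$ on the neighborhood $\delta_r(D)$ of the origin. It has the
required lower bound, with $C=\beta r^{-2}$.
\end{proof}

\subsection{Proof of the key lemma}

\begin{proof}[Proof of Lemma~\ref{lem:key}]
With $g$ ranging over all profiles, define
\[
\tau_+=\sup_{g,\ h>0}\frac{g(h)}h,\qquad\tau_-=\inf_{g,\ h<0}\frac{g(h)}h .
\]
By Lemma~\ref{lem:profile}, these numbers are finite, they belong to
$\overline I$, and $\tau_-\le t_0\le\tau_+$. If $\iota=1$, then $\tau_-\ge0$.
This proves (b).

Let $t_0<t<\tau_+$. By definition, there are a profile $g$ and a number $h_+>0$
with $g(h_+)>th_+$. For $h_-=-1$, we have $g(h_-)\ge t_0h_->th_-$. So
Lemma~\ref{lem:glue} applies. The case $\tau_-<t<t_0$ is symmetric, with
$h_+=1$. Since $v$ is strictly psh and $\kappa$ is arbitrary, we obtain (c) by
subtracting a small multiple of $|z|^2$ from $v$.

Now let $g$ be any profile. Evaluating (c) at $\delta_r(h/2,0)$, we find that
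$g(h)\ge th$ for all $h\in\R$ and all $t\in(\tau_-,\tau_+)\setminus\{t_0\}$. By
Lemma~\ref{lem:profile}, the same holds for $t=t_0$. Hence
$g(h)\ge\max\{\tau_-h,\tau_+h\}$. The reverse inequality is the definition of
$\tau_\pm$. So there is exactly one profile, and (a) follows from the
compactness in Lemma~\ref{lem:profile}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AKM} Y. Ameur, N.-G. Kang, N. Makarov, \emph{Rescaling Ward identities
in the random normal matrix model}, Constr. Approx. 50 (2019), 63--127.

\bibitem{BT} E. Bedford, B. A. Taylor, \emph{The Dirichlet problem for a complex
Monge--Amp\`ere equation}, Invent. Math. 37 (1976), 1--44.

\bibitem{Berman} R. Berman, \emph{Bergman kernels and equilibrium measures for
polarized pseudoconcave domains}, Internat. J. Math. 21 (2010), 77--115.

\bibitem{BBW} R. Berman, S. Boucksom, D. Witt Nystr\"om, \emph{Fekete points and
convergence towards equilibrium measures on complex manifolds}, Acta Math. 207
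(2011), 1--27.

\bibitem{BS} T. Bloom, B. Shiffman, \emph{Zeros of random polynomials on
$\C^m$}, Math. Res. Lett. 14 (2007), 469--479.

\bibitem{BLM} D. Burns, N. Levenberg, S. Ma'u, \emph{Exterior Monge--Amp\`ere
solutions}, Adv. Math. 222 (2009), 331--358.

\bibitem{CW} J. Cronvall, A. Wennman, \emph{A direct approach to soft and hard
edge universality for random normal matrices}, arXiv:2511.18628.

\bibitem{Dem} J.-P. Demailly, \emph{Estimations $L^2$ pour l'op\'erateur $\dbar$
d'un fibr\'e vectoriel holomorphe semi-positif au-dessus d'une vari\'et\'e
k\"ahl\'erienne compl\`ete}, Ann. Sci. \'Ecole Norm. Sup. 15 (1982), 457--511.

\bibitem{HW} H. Hedenmalm, A. Wennman, \emph{Planar orthogonal polynomials and
boundary universality in the random normal matrix model}, Acta Math. 227 (2021),
309--406.

\bibitem{Karami} A. Karami, \emph{Zeros of random Reinhardt polynomials},
arXiv:1207.5764.

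\bibitem{Lempert} L. Lempert, \emph{Symmetries and other transformations of the
complex Monge--Amp\`ere equation}, Duke Math. J. 52 (1985), 869--885.

\bibitem{Lub} D. S. Lubinsky, \emph{Universality type limits for Bergman
orthogonal polynomials}, Comput. Methods Funct. Theory 10 (2010), 135--154.

\bibitem{Molag} L. D. Molag, \emph{A pluricomplex error-function kernel at the
edge of polynomial Bergman kernels}, arXiv:2604.04661.

\bibitem{SZ} B. Shiffman, S. Zelditch, \emph{Equilibrium distribution of zeros
of random polynomials}, Int. Math. Res. Not. 2003, no.~1, 25--49.

\bibitem{Totik} V. Totik, \emph{Christoffel functions on curves and domains},
Trans. Amer. Math. Soc. 362 (2010), 2053--2087.

\bibitem{Walsh} J. B. Walsh, \emph{Continuity of envelopes of plurisubharmonic
functions}, J. Math. Mech. 18 (1968), 143--148.

\end{thebibliography}

\end{document}
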